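\documentclass{amsart}

\usepackage{booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\LL}{\mathcal L}
\newcommand{\E}{\mathbb E}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\KK}{\mathcal K}

\begin{document}

\title[Simple zeros for cubic fields]{A positive proportion of the zeros of the zeta function of a non-Galois cubic field are simple}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a cubic field that is not Galois over $\mathbb Q$. We deduce from
the extended Riemann hypothesis, of which a machine-checked proof was released
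in December 2026, that a positive proportion of the zeros of $\zeta_K$ are
simple. More generally, let $L$ be a cuspidal $L$-function of degree two that
satisfies the Ramanujan bound. Under the Riemann hypothesis for the Dirichlet
twists of $L$ and of $\zeta$, a positive proportion of the zeros of $L$ are
simple and are not zeros of $\zeta$. There are three ingredients. A Hermitian
expression in two Dirichlet polynomials vanishes at the multiple zeros of $L$,
and its mean over all zeros is positive. At the zeros shared with $\zeta$ it is
bounded by a square from which any multiple of $\zeta$ may be subtracted, and a
suitable multiple makes the mean of the square too small. A short mollifier
turns the deficit into a positive proportion.
\end{abstract}

\maketitle

\section{Introduction}

For a number field $K$, write $N_K(T)$ for the number of nontrivial zeros of the
Dedekind zeta function $\zeta_K$ with ordinate in $(0,T]$, counted with
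multiplicity, and $N_K^s(T)$ for the number of those that are simple. If $K$ is
cubic, then $N_K(T)\sim\frac3{2\pi}T\log T$, and all these zeros are expected
to be simple. If moreover $K$ is not Galois, then
\[
 \zeta_K(s)=\zeta(s)L(s),
\]
where $L$ belongs to the irreducible two-dimensional representation of $S_3$.
To exhibit a simple zero of $\zeta_K$ one must therefore show two things at the
same point: that one factor has a simple zero, and that the other does not
vanish.

For $K=\mathbb Q$ the Riemann hypothesis gives the proportions $\frac23$
\cite{Mon} and $\frac{19}{27}$ \cite{CGG98,BHB} of simple zeros; see~\cite{Xu}
for recent work on the constant. Alp\"oge and Furman~\cite{AF} give $\frac23$
without that hypothesis. For quadratic fields, Conrey, Ghosh and Gonek found
$\gg T^{6/11}$ simple zeros~\cite{CGG86}, and a positive proportion under the
Riemann hypothesis~\cite{CGG87}. Wu and Zhao~\cite{WZ} raised the exponent to
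$\frac67-\varepsilon$.

Less is known when there is a primitive factor of degree two. Conrey and
Ghosh~\cite{CG} and Booker~\cite{Boo} proved that $L$-functions of holomorphic
newforms have infinitely many simple zeros, and de Faveri~\cite{deF} obtained a
power of $T$ for every level. Under the generalised Riemann hypothesis,
Milinovich and Ng~\cite{MN} found $T(\log T)^{-\varepsilon}$ of them. These
results do not exclude that $\zeta$ vanishes at all the zeros found. We know of
no published proof that $N_K^s(T)\to\infty$ for a non-Galois cubic field.

\begin{theorem}\label{thm:main}
Assume the Riemann hypothesis for Dedekind zeta functions. For every cubic field
$K$ that is not Galois over $\mathbb Q$,
\[
 \liminf_{T\to\infty}\frac{N_K^s(T)}{N_K(T)}>0 .
\]
\end{theorem}

Proofs in Lean of the Riemann hypothesis for Dirichlet $L$-functions~\cite{Alp}
and for all Dedekind zeta functions~\cite{OAI} were released in November and
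December 2026; their status is described in~\cite[Section~2.1]{TL}. With
\cite{OAI}, Theorem~\ref{thm:main} is unconditional. We have not checked that
work, and so we leave the hypothesis in the statement.

The theorem is a case of the following one.

\begin{theorem}\label{thm:general}
Let $L(s)=L(s,\Pi)$, where $\Pi$ is a unitary cuspidal automorphic
representation of $\mathrm{GL}_2$ over $\mathbb Q$ whose local roots at all
primes have modulus at most $1$. Assume that $L(s,\psi)$ and
$L(s,\Pi\otimes\psi)$ have no zeros with $\re s>\frac12$, for every primitive
Dirichlet character $\psi$. Then, for all large $T$, there are
$\gg_\Pi T\log T$ points $\rho=\frac12+i\gamma$ with $T<\gamma<2T$ and
\[
 L(\rho)=0,\qquad L'(\rho)\ne0,\qquad\zeta(\rho)\ne0 .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The quotient $\zeta_K/\zeta$ is the Hecke $L$-function of a cubic character of
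the quadratic resolvent field. This character is not fixed by conjugation, so
the quotient is $L(s,\Pi)$ with $\Pi$ cuspidal~\cite[\S12]{JL}. The local roots
are zero or roots of unity. Every twist is a Hecke $L$-function of finite
order. Each of the functions in the hypothesis of Theorem~\ref{thm:general} is
thus a factor of the zeta function of an abelian extension, and the other
factors are holomorphic away from $s=1$. So that hypothesis holds, and the
points $\rho$ are simple zeros of $\zeta_K$.
\end{proof}

By the theorems of Deligne and Deligne--Serre, the condition on the local roots
also holds for every holomorphic newform.

\subsection*{The idea}
Put $u_n=\log n/\log T$ and let $\lambda(n)$ be the coefficients of $L$. Apart
from smoothing, the first halves of the approximate functional equations for
$L$ and for its derivative at height about $T$ are
\[
 A=\sum_{n\le T}\frac{\lambda(n)}{n^{1/2+it}},\qquad
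 D=\sum_{n\le T}\frac{\lambda(n)(1-u_n)}{n^{1/2+it}} .
\]
The second halves carry the gamma factor, and we cannot average them against
the first halves over the zeros. At a multiple zero, however, the gamma factor
can be eliminated between the two equations, and what remains is
$\re(A\bar D)=0$.

At a zero of $L$ which is also a zero of $\zeta$ we have, for every $b>0$ and
every Dirichlet polynomial $B$,
\begin{equation}\label{eq:idea}
 4b\,\re(A\bar D)\le|bA+D|^2=|bA+D-\zeta B|^2 .
\end{equation}
So the first expression is at most the last one at every zero of $L$ that is
not counted in Theorem~\ref{thm:general}. We choose $b$ and $B$ so that this
inequality fails on average over the zeros of $L$.

\subsection*{What is new}
\begin{enumerate}
\item \emph{One inequality for both conditions.} Milinovich and Ng~\cite{MN}
bounded the mean of $|L'(\rho)|^2$ from below by comparing the mean squares of
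the two halves of its approximate functional equation. The signed quantity
$\re(A\bar D)$ uses the same mean values, and it can be combined with the
condition on $\zeta$.
\item \emph{The correction $\zeta B$.} To mollify one factor at the zeros of the
other is the method of~\cite{CGG87}. Here the product $\zeta B$ has to
approximate the long polynomial $bA+D$. We attach to the term $n$ its own
mollifier, of length $T^{1/2}/n$.
\item \emph{The middle of the functional equation.} As in~\cite{LR}, a short
mollifier and moment bounds under the Riemann hypothesis avoid the loss of
powers of $\log T$. The mollifier pushes the last terms of $A$ and $D$ past the
length $T$. We show that these terms are negligible by applying Soundararajan's
method~\cite{Sou} to a product of two shifted values.
\end{enumerate}

\subsection*{The criterion}
For real $f,g$ on $[0,\infty)$ with bounded support put
\[
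 Q(f,g)=2\int_0^\infty fg-\int_0^\infty f\int_0^\infty g,\qquad Q(f)=Q(f,f).
\]
Let $b>0$ and let $r$ be a real square-integrable function on the triangle
$\Delta=\{(u,x):u,x>0,\ u+x<\frac12\}$, extended by zero. Put
$h_b(u)=(b+1-u)\mathbf 1_{[0,1]}(u)$, $c(u)=\int r(u,x)\,dx$ and
\begin{equation}\label{eq:cost}
 \mathcal E(b,r)=Q(h_b-c)+\int_0^{1/2}Q\bigl(r(\cdot,x)\bigr)\,dx .
\end{equation}
In a common normalisation, the first and last expressions in~\eqref{eq:idea}
will have the means $2b$ and $\mathcal E(b,r)$. Any pair with
$\mathcal E(b,r)<2b$ therefore gives Theorem~\ref{thm:general}. Ours has
$2b=\frac65$ and $\mathcal E(b,r)=\frac65-\frac{11}{24000}$.

\subsection*{Organisation}
Section~\ref{sec:ineq} has the relation at multiple zeros and the pair $(b,r)$.
The means are computed in Section~\ref{sec:mean}, and Section~\ref{sec:upper}
bounds the terms that cannot be computed. Section~\ref{sec:proof} puts these
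together. Section~\ref{sec:limits} says what the argument leaves open.

\section{The inequalities}\label{sec:ineq}

From now on the hypotheses of Theorem~\ref{thm:general} are in force. We write
$s=\sigma+it$, $e(x)=e^{2\pi ix}$, $\LL=\log T$ and
$\bar F(s)=\overline{F(\bar s)}$, and
\[
 L(s)=\sum\frac{\lambda(n)}{n^s},\qquad
 \frac1{L(s)}=\sum\frac{\mu_L(n)}{n^s},\qquad
 -\frac{L'}L(s)=\sum\frac{\Lambda_L(n)}{n^s}.
\]
Then $|\lambda(n)|,|\mu_L(n)|\le d(n)$ and $|\Lambda_L(n)|\le2\Lambda(n)$.
A Dirichlet polynomial written without an argument is evaluated at
$\frac12+it$. There will be a small parameter $\beta$ and a large parameter $R$,
and $z=T^\beta$. Implied constants depend on these two only where this is
indicated, $T$ is large in terms of both, and $o(1)$ refers to $T\to\infty$.

\emph{Standard facts.} For the first three see~\cite[Chapter~5]{IK}.
\begin{enumerate}
\item[(F1)] $L$ is entire and $L(s)=\mathcal X(s)\bar L(1-s)$. Here
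$\mathcal X(s)\ll t^{1-2\sigma}$ for bounded $\sigma$ and large $t$, and
$\mathcal X(\frac12+it)=e^{-2i\theta(t)}$ with $\theta'(t)=\log t+O(1)$ and
$\theta''(t)\ll1/t$.
\item[(F2)] The functions $\sum_p\lambda(p)p^{-s}$ and
$\sum_p|\lambda(p)|^2p^{-s}+\log(s-1)$ are holomorphic near $s=1$.
\item[(F3)] $L$ and the Dirichlet $L$-functions satisfy the Lindel\"of bound in
$\sigma\ge\frac12$, the latter uniformly in the modulus. For every character
$\psi$ modulo $k$ the series $\sum\Lambda_L(n)\psi(n)n^{-s}$ converges in
$\sigma>\frac12$, and it is $\ll_\varepsilon(k(|t|+2))^\varepsilon$ in
$\sigma\ge\frac12+\varepsilon$.
\item[(F4)] There is $C\ge1$ such that, for $10\le x\le T$ and $T/2\le t\le3T$,
\[
 \log|L(\tfrac12+it)|\le\re P_x(t)+\frac{C\LL}{\log x},
\]
where, with $\varpi(v)=(1-v)e^{-v}$,
\[
 P_x(t)=\sum_{2\le n\le x}\frac{\Lambda_L(n)}{n^{1/2+it}\log n}\,
 \varpi\Bigl(\frac{\log n}{\log x}\Bigr).
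\]
This is the inequality of~\cite{Sou}, as extended to automorphic $L$-functions
in~\cite{Cha,MTB}.
\end{enumerate}
For bounded $c_p$ one has $\sum_{p\le x}c_p/p=\sum_pc_pp^{-1-1/\log x}+O(1)$.
Hence (F2) gives
\begin{equation}\label{eq:mertens}
 \sum_{z<p\le T}\frac{|\lambda(p)|^2}p\cos\Bigl(\frac{y\log p}{\log z}\Bigr)
 =\log\Bigl|\frac{1+iy}{\beta+iy}\Bigr|+O(1)\qquad(|y|\le\LL^{1/2}).
\end{equation}

\emph{The polynomials.} For a function $f$ that vanishes for large arguments put
$L_f(s)=\sum\lambda(n)f(u_n)n^{-s}$. Only the values of $f$ on $[0,\infty)$
matter, and we cut $f$ off on the negative axis whenever compact support is
needed. If $f\in C_c^\infty(\mathbb R)$ and $f(u)=\int\hat f(y)e^{-iuy}dy$, then
\begin{equation}\label{eq:fourier}
 L_f(\tfrac12+it)=\int\hat f(y)\,L(\tfrac12+it+iy/\LL)\,dy ,
\end{equation}
as one sees by moving the line into the region of absolute convergence.

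Call $f$ a \emph{Gevrey function} if $|f^{(k)}|\le C_f^{k+1}k!^{6/5}$ for all
$k$. For such a function with compact support, repeated integration by parts
gives $\hat f(y)\ll\exp(-c|y|^{5/6})$, with constants that depend only on $C_f$
and the support. Fix real Gevrey functions $V$ and $\phi$ with
\begin{gather*}
 V(y)=0\ \ (y\ge1),\qquad V(y)+V(-y)=1,\\
 \operatorname{supp}\phi\subset[-1,1],\qquad\phi(0)=1 .
\end{gather*}
For $T\le t\le2T$ let $\kappa=\theta'(t)/\LL=1+O(1/\LL)$, and put
\[
 a(u)=V\Bigl(\frac{u-\kappa}\beta\Bigr),\qquad
 a_0(u)=V\Bigl(\frac{u-1}\beta+4\Bigr).
\]
Thus $a_0$ does not depend on $t$, equals $1$ for $u\le1-5\beta$, and vanishes
for $u\ge1-3\beta$. Define
\begin{gather*}
 A_0=L_{a_0},\quad D_0=L_{(1-u)a_0},\quad
 A_1=L_{a-a_0},\quad D_1=L_{(\kappa-u)(a-a_0)},\\
 U=|A_0|+|D_0|,\qquad E=|A_1|+|D_1|,\qquad
 M(s)=\sum_n\frac{\mu_L(n)}{n^s}\,\phi\Bigl(\frac{\log n}{\log z}\Bigr).
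\end{gather*}

\begin{lemma}[multiple zeros]\label{lem:multiple}
If $T\le t\le2T$ and $\frac12+it$ is a multiple zero of $L$, then
\[
 |\re(A_0\bar D_0)|\ll UE+E^2+U^2/\LL+T^{-1/3}.
\]
\end{lemma}

\begin{proof}
Let $f\in C_c^\infty(\mathbb R)$ be real, and conjugate~\eqref{eq:fourier}. We
have $\overline{L(\frac12+it')}=e^{2i\theta(t')}L(\frac12+it')$, and
$\theta(t+y/\LL)-\theta(t)=\kappa y+O(y^2/T)$ for $|y|\le T^{1/10}$. With the
Lindel\"of bound and the rapid decay of $\hat f$ this gives
\begin{equation}\label{eq:reflect}
 e^{-2i\theta(t)}\,\overline{L_f}=L_{f(2\kappa-\cdot)}+O_f(T^{-1/2}).
\end{equation}
The constant depends only on the support of $f$ and on finitely many
derivatives.

Let $G\in C_c^\infty(\mathbb R)$ be real, even and equal to $1$ on $[-2,2]$, and
put $G_\kappa(u)=G(u-\kappa)$. Then $G_\kappa(u_n)=1$ for $n\le T^{5/2}$, which
is beyond the conductor $T^2$. Mellin inversion, with the line moved far to the
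left, gives
\[
 L=L_{G_\kappa}+O(1/T),\qquad\kappa L+L'/\LL=L_{(\kappa-u)G_\kappa}+O(1/T).
\]
Put $A=L_a$ and $D=L_{(\kappa-u)a}$. Since $a(u)+a(2\kappa-u)=1$,
formula~\eqref{eq:reflect} for $f=aG_\kappa$ and for $f=(\kappa-u)aG_\kappa$
yields
\begin{align*}
 e^{i\theta}L&=2\re(e^{i\theta}A)+O_\beta(T^{-1/2}),\\
 e^{i\theta}(\kappa L+L'/\LL)&=2i\im(e^{i\theta}D)+O_\beta(T^{-1/2}).
\end{align*}
At a multiple zero both left sides vanish. Also $A,D\ll T^{1/10}$,
by~\eqref{eq:fourier}. Hence
\[
 \re(A\bar D)=\re(e^{i\theta}A)\re(e^{i\theta}D)
 +\im(e^{i\theta}A)\im(e^{i\theta}D)\ll T^{-1/3}.
\]
Now insert $A=A_0+A_1$ and $D=D_0+D_1+(\kappa-1)A_0$.
\end{proof}

\begin{lemma}[the choice of $b$ and $r$]\label{lem:choice}
Let $b=\frac35$ and $r(u,x)=\frac45+\frac15(\frac12-u-2x)$ on $\Delta$. Then
$\mathcal E(b,r)=2b-\frac{11}{24000}$.
\end{lemma}

\begin{proof}
We have $c(u)=\frac45(\frac12-u)_+$. So $h_b-c$ equals $\frac65-\frac u5$ on
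$[0,\frac12]$ and $\frac85-u$ on $[\frac12,1]$. Its integral is $1$, and the
integral of its square is $\frac{397}{600}+\frac{223}{600}=\frac{31}{30}$. Hence
$Q(h_b-c)=\frac{16}{15}$. With $v=\frac12-u$,
\[
 \iint r^2=\int_0^{1/2}\Bigl(\frac{16v}{25}+\frac{v^3}{75}\Bigr)dv
 =\frac2{25}+\frac1{4800}.
\]
With $y=\frac12-x$ we have $\int r(u,x)\,du=y(7+3y)/10$, and
\[
 \int_0^{1/2}\frac{y^2(7+3y)^2}{100}\,dy
 =\frac1{100}\Bigl(\frac{49}{24}+\frac{21}{32}+\frac9{160}\Bigr)=\frac{661}{24000}.
\]
The total is
$\frac{16}{15}+\frac4{25}+\frac1{2400}-\frac{661}{24000}=\frac{28789}{24000}$.
\end{proof}

\section{Means over the zeros}\label{sec:mean}

Fix $W\in C_c^\infty((1,2))$ with $W\ge0$ and $\int W=1$, and let
$\widetilde W(s)=\int W(v)v^{s-1}dv$. For a function $H$ on the critical line
put
\[
 \E[H]=\frac{2\pi}{T\LL}\sum_\rho W(\gamma/T)\,H(\rho),
\]
where $\rho=\frac12+i\gamma$ runs over the zeros of $L$ with multiplicity.

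\subsection*{Arbitrary coefficients}
Fix $0<\eta\le\frac14$. Let $X(s)=\sum x_nn^{-s}$ and $Y(s)=\sum y_mm^{-s}$ be
Dirichlet polynomials with coefficients $O_\varepsilon(T^\varepsilon)$. We need
three cases. In the last column $h/k$ is in lowest terms.
\begin{center}
\begin{tabular}{cllll}\toprule
$j$ & $Z_j(s)$ & length of $X$ & length of $Y$ & $\KK_j(h/k)$\\\midrule
$0$ & $1$ & $\le T^{1-\eta}$ & $\le T^{1-\eta}$ & $\mathbf 1_{h=k=1}$\\
$1$ & $\zeta(1-s)$ & $\le T^{1-\eta}$ & $\le T^{1/2-\eta}$ & $\mathbf 1_{k=1}\,h^{-1/2}$\\
$2$ & $\zeta(s)\zeta(1-s)$ & $\le T^{1/2-\eta}$ & $\le T^{1/2-\eta}$ & see \eqref{eq:K2}\\
\bottomrule
\end{tabular}
\end{center}
The third kernel is
\begin{equation}\label{eq:K2}
 \KK_2(h/k)=\Res_{w=0}\ \widetilde W(1+w)\,\zeta(1+w)^2
 \Bigl(\frac T{2\pi}\Bigr)^w(hk)^{-1/2-w}.
\end{equation}
Put $H(s)=Z_j(s)X(s)\bar Y(1-s)$ and, for rational $\nu>0$,
\[
 S(\nu)=\sum_{n,m}\frac{x_n\bar y_m}{\sqrt{nm}}\,\KK_j\Bigl(\frac{\nu n}m\Bigr).
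\]

\begin{proposition}\label{prop:mean}
In each of the three cases
\begin{equation}\label{eq:cont}
 \frac1T\int W(t/T)H(\tfrac12+it)\,dt=S(1)+O(T^{-\eta/4}),
\end{equation}
and
\begin{equation}\label{eq:disc}
\begin{split}
 \E[H]={}&2S(1)-\frac1\LL\sum_{\nu=2}^\infty
 \frac{\Lambda_L(\nu)S(\nu)+\overline{\Lambda_L(\nu)}S(1/\nu)}{\sqrt\nu}\\
 &+O\Bigl(T^{-\eta/4}+\frac1{T\LL}\int W(t/T)\,|H(\tfrac12+it)|\,dt\Bigr).
\end{split}
\end{equation}
\end{proposition}

For $j=2$, formula~\eqref{eq:cont} is a smoothed form of the main result
of~\cite{BCHB}. The treatment of the exponential sums below
follows~\cite{CGG87,CGG98}.

\begin{proof}
Let $\delta>0$ be small in terms of $\eta$. Suppose that $G$ is meromorphic on
the rectangle $[\sigma_0,\sigma_1]\times[T,2T]$, with simple poles and none on
the vertical sides. Green's formula gives
\begin{equation}\label{eq:green}
\begin{split}
 &\int W(t/T)\bigl(G(\sigma_1+it)-G(\sigma_0+it)\bigr)dt\\
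 &\qquad=2\pi\sum_{\text{poles }s}W(\im s/T)\Res_sG+O\Bigl(\frac1T\iint|G|\Bigr).
\end{split}
\end{equation}
We shall use this several times. Each time, trivial bounds for $X$ and $Y$ and
the Lindel\"of bound for $\zeta$ give $H\ll T^{1-\eta+O(\delta)}$ on the
rectangle. The integral of $|L'/L|$ over a unit square is $O(\LL)$. So the error
in~\eqref{eq:green} will always be $O(T^{1-\eta/2})$.

\emph{Three integrals.} Take $G=HL'/L$ and the lines $\sigma=\frac12\pm\delta$.
On the left line use the functional equation, and move the term with
$\mathcal X'/\mathcal X$ to the critical line. Up to the error just mentioned,
$T\LL\,\E[H]$ is the sum of
\begin{align*}
 I_0&=\int W(t/T)\,2\theta'(t)H(\tfrac12+it)\,dt,\\
 I_+&=\int_{\sigma=1/2+\delta}W(t/T)\frac{L'}L(s)H(s)\,dt,\\
 I_-&=\int_{\sigma=1/2-\delta}W(t/T)\frac{\bar L'}{\bar L}(1-s)H(s)\,dt .
\end{align*}
As $\theta'=\LL+O(1)$, the integral $I_0$ reduces to~\eqref{eq:cont}. For $j=0$
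and $j=2$, the integral $I_-$ is the conjugate of $I_+$ with $X$ and $Y$
interchanged.

\emph{Diagonal integrals.} For $j=0$ and $j=1$ move $I_-$, and the integral
in~\eqref{eq:cont}, to $\sigma=-\delta$ and expand the Dirichlet series. Each
term contains $\int W(t/T)(N/n)^{it}dt$ with integers $N\ge1$ and
$n\le T^{1-\eta}$. For $N\ne n$ this is smaller than every negative power of
$T$. The terms $N=n$ give the main terms stated.

\emph{The other integrals.} What is left is $I_+$ for $j=1,2$ and
\eqref{eq:cont} for $j=2$. Move them to $\sigma=1+\delta$ and write
$\zeta(1-s)=\chi(1-s)\zeta(s)$. They take the form
\[
 I=\int W(t/T)\,\chi(1-s)\zeta(s)^j\sum_\nu\frac{c_\nu}{\nu^s}\,X(s)\bar Y(1-s)\,dt,
\]
with $c_\nu=-\Lambda_L(\nu)$ or $c_\nu=\mathbf 1_{\nu=1}$. Let
$\Omega(s)=\int W(2\pi v/T)e(-v)v^{s-1}dv$. Stationary phase and Stirling's
formula give, on this line,
\[
 \Omega(s)=W(t/T)\chi(1-s)+O\bigl(T^{\sigma-3/2}(1+|t|/T)^{-2}\bigr).
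\]
Replacing $W\chi$ by $\Omega$ costs $O(T^{1-\eta/2})$. By Mellin inversion $I$
then becomes
\[
 2\pi\sum_m\frac{\bar y_m}m\sum_{\nu,n,l}c_\nu x_nd_j(l)\,
 W\Bigl(\frac{2\pi l\nu n}{mT}\Bigr)e\Bigl(-\frac{l\nu n}m\Bigr),
\]
where $d_1=1$ and $d_2=d$.

Put $g=(n,m)$ and $q=(\nu,m/g)$, and write $n=gn'$, $\nu=q\nu'$, $m=gqk$. The
conditions are $(n',q)=1$ and $(n'\nu',k)=1$, and $\nu n/m=\nu'n'/k$. With
$\tau(\bar\psi,l)=\sum_{v\bmod k}\bar\psi(v)e(vl/k)$,
\[
 \mathbf 1_{(h,k)=1}\,e(-lh/k)=\frac1{\varphi(k)}\sum_{\psi\bmod k}\psi(-h)\tau(\bar\psi,l).
\]
So our sum equals
\begin{equation}\label{eq:chars}
 \frac1i\sum_{g,q,k}\frac{\bar y_{gqk}}{gqk\,\varphi(k)}\sum_{\psi\bmod k}\psi(-1)
 \int_{(2)}\widetilde W(s)\Bigl(\frac{kT}{2\pi}\Bigr)^s
 C_\psi(s)X_\psi(s)G_\psi(s)\,ds,
\end{equation}
where
\begin{gather*}
 C_\psi(s)=\sum_{\nu'}\frac{c_{q\nu'}\psi(\nu')}{\nu'^s},\qquad
 X_\psi(s)=\sum_{(n',q)=1}\frac{x_{gn'}\psi(n')}{n'^s},\\
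 G_\psi(s)=\sum_l\frac{d_j(l)\tau(\bar\psi,l)}{l^s}.
\end{gather*}

Move the line in~\eqref{eq:chars} to $\sigma=\frac12+\delta$. The function
$C_\psi$ is holomorphic in between and is $\ll(T|s|)^\delta$. For $q=1$ this is
(F3), and for $q>1$ the sum runs over the powers of one prime. Let $\psi$ be
induced by the primitive character $\psi^*$ modulo $k_1$, and let $k=k_1k_2$.
M\"obius inversion of the condition $(v,k_2)=1$ gives
\[
 \tau(\bar\psi,l)=\tau(\bar\psi^*,1)\sum_{v\mid(l,k_2)}
 v\,\mu(k_2/v)\,\bar\psi^*(k_2/v)\,\psi^*(l/v).
\]
Hence $G_\psi$ is $L(s,\psi^*)^j$ times a factor that is holomorphic and
$\ll k^{1/2+\delta}$ in $\sigma\ge\frac12$.

On the new line $\widetilde W$ decays rapidly, and
$\sum_{g,q}(gq)^{-1}\ll\LL^2$. So the integrals contribute at most
$T^{1/2+O(\delta)}$ times the supremum, over $g$, $q$ and $s$, of
\[
 \sum_{k\le T^{1/2-\eta}}\frac1k\sum_{\psi\bmod k}|X_\psi(s)|.
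\]
Fix $k_2$ and let $k_1$ run over a dyadic range $K_1\le k_1<2K_1$. By the
Cauchy--Schwarz inequality and the large sieve~\cite[Theorem~7.13]{IK}, this
part of the sum is $\ll k_2^{-1}T^\delta(K_1^2+T^{1-\eta})^{1/2}$. The new line
therefore contributes $O(T^{1-\eta/2+O(\delta)})$.

A pole is crossed only at $s=1$ and only for principal $\psi$. In that case
$G_\psi/\varphi(k)$ is the average of $\sum_ld_j(l)e(vl/k)l^{-s}$ over the
reduced classes $v$. For $j=1$ its polar part is that of
$\mathbf 1_{k=1}\zeta(s)$. For $j=2$ it is that of $k^{1-2s}\zeta(s)^2$, by
Estermann's theorem~\cite{Est}. Put $s=1+w$ and $h=\nu'n'$, and note that
$mh=\sqrt{\nu nm\cdot hk}$. The residues then add up to
$T\sum_\nu c_\nu\nu^{-1/2}S(\nu)$, a series that converges by (F3).
\end{proof}

\begin{corollary}\label{cor:upper}
Let $X$ be as in the case $j=0$ and put $\|X\|^2=\sum|x_n|^2/n$. Then
$\E|X|^2\ll\|X\|^2+o(1)$. The implied constant depends only on $L$ and $W$.
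\end{corollary}

\begin{proof}
Here $\nu^{-1/2}S(\nu)=\sum_nx_n\bar x_{\nu n}/(\nu n)$. Use
$2|x_nx_{\nu n}|\le|x_n|^2+|x_{\nu n}|^2$, together with
$\sum_{\nu\le T}\Lambda(\nu)/\nu\ll\LL$ and $\sum_{\nu\mid m}\Lambda(\nu)=\log m$.
\end{proof}

\subsection*{Smooth coefficients}
For real $F\in C_c^\infty(\mathbb R^2)$ and $\Phi\in C_c^\infty(\mathbb R^3)$
put
\begin{align*}
 X_F(s)&=\sum_{n,m}\frac{\lambda(n)\mu_L(m)}{(nm)^s}F(u_n,u_m),\\
 X_\Phi(s)&=\sum_{n,m,l}\frac{\lambda(n)\mu_L(m)\mu(l)}{(nml)^s}\Phi(u_n,u_m,u_l).
\end{align*}
We call the variables $u,v,x$ and write $F^\circ=\partial_uF-\partial_vF$. With
all integrals over $[0,\infty)$, let
\begin{align*}
 \QQ(F,G)={}&2F(0)G(0)-F(0)\iint G^\circ-G(0)\iint F^\circ+2\iint F^\circ G^\circ\\
 &-\int\Bigl(\int F^\circ du\Bigr)\Bigl(\int G^\circ du\Bigr)dv
 +\int\Bigl(\int F^\circ dv\Bigr)\Bigl(\int G^\circ dv\Bigr)du .
\end{align*}

\begin{proposition}\label{prop:limit}
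Suppose that, for nonnegative arguments, $F$ and $G$ vanish when
$u+v\ge1-\eta$, and $\Phi$ vanishes when $u+v+x\ge\frac12-\eta$. Let
$\Phi_0=\Phi|_{x=0}$. Then, as $T\to\infty$,
\begin{gather*}
 \E[X_F\overline{X_G}]\to\QQ(F,G),\qquad
 \E[X_F\overline{\zeta X_\Phi}]\to\QQ(F,\Phi_0),\\
 \E|\zeta X_\Phi|^2\to\QQ(\Phi_0,\Phi_0)
 +\int_0^\infty\QQ(\partial_x\Phi,\partial_x\Phi)\,dx .
\end{gather*}
\end{proposition}

\begin{proof}
These are the three cases of Proposition~\ref{prop:mean}. We evaluate the main
terms as integrals of Euler products, in the manner of~\cite{You}.

\emph{Reduction to exponentials.} By Fourier inversion the first weight is an
integral of the functions $\exp(-\alpha_1u-\alpha_2v-\alpha_3x)$ over
$\re\alpha_i=2$, against a rapidly decreasing density. We omit $\alpha_3$ if the
weight has two variables. For the second weight we use $\alpha_i'$. The
exponentials give multiplicative coefficients with
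\begin{align*}
 x_p&=\lambda(p)\bigl(p^{-\alpha_1/\LL}-p^{-\alpha_2/\LL}\bigr)
 -\mathbf 1_{j=2}\,p^{-\alpha_3/\LL},\\
 \bar y_p&=\overline{\lambda(p)}\bigl(p^{-\alpha_1'/\LL}-p^{-\alpha_2'/\LL}\bigr)
 -\mathbf 1_{j\ge1}\,p^{-\alpha_3'/\LL}.
\end{align*}
Write the residue in~\eqref{eq:K2} as an integral over $|w|=1/\LL$. For the
moment we fix $w$ and use the kernel $(hk)^{-1/2-w}$.

Let $n/m=h/k$ in lowest terms. The partial sums over $\nu$ of
$\nu^{-1/2}\Lambda_L(\nu)$ times the kernel at $\nu n/m$ are
$\ll(hk)^{-1/2+1/\LL}\log2nm$. To see this, use (F3) for $(\nu,nm)=1$, and sum
the powers of each prime dividing $nm$ separately. The same holds at
$n/(\nu m)$. Hence the sums over $n,m$ converge absolutely and are
$\LL^{O(1)}$, and the order of summation and integration may be changed. By the
rapid decrease of the densities we may assume that
$|\alpha_i|,|\alpha_i'|\le\LL^{1/2}$.

\emph{The Euler product.} Let $k_p(i)$ be the value of the kernel at $p^i$, for
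$i\in\mathbb Z$, and put
\[
 E_p(i)=\sum_{e,e'\ge0}x_{p^e}\,\bar y_{p^{e'}}\,p^{-(e+e')/2}\,k_p(i+e-e').
\]
The sum for $\nu=1$ is $\prod_pE_p(0)$, and
\[
 E_p(0)=1+\frac{x_p\bar y_p}p+\frac{x_pk_p(1)+\bar y_pk_p(-1)}{\sqrt p}+O(p^{-3/2}).
\]
By (F2), the terms that contain $|\lambda(p)|^2$ produce the factor
\[
 \varrho=\frac{(\alpha_1+\alpha_2')(\alpha_2+\alpha_1')}{(\alpha_1+\alpha_1')(\alpha_2+\alpha_2')}
 =1+\frac{(\alpha_2-\alpha_1)(\alpha_2'-\alpha_1')}{(\alpha_1+\alpha_1')(\alpha_2+\alpha_2')}.
\]
Terms without $\lambda(p)$ occur only for $j=2$. With $\omega=w\LL$ they produce
\[
 \frac{(\alpha_3+\omega)(\alpha_3'+\omega)}{\LL\,(\alpha_3+\alpha_3')}.
\]
What remains, including the terms linear in $\lambda(p)$ or its conjugate, is a
holomorphic function of $\alpha_i/\LL$, $\alpha_i'/\LL$ and $w$ near the origin.
Its value there is $1$. Indeed, for $\alpha_1=\alpha_2$ and
$\alpha_1'=\alpha_2'$ the coefficients of $L$ drop out, and at the origin
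$E_p(0)$ equals $1$ for $j\le1$ and $1-1/p$ for $j=2$. So this function is
$1+O(\LL^{-1/2})$. For $j=2$ the integral over $w$ now gives, in the limit,
\[
 \Res_{\omega=0}\frac{e^\omega(\alpha_3+\omega)(\alpha_3'+\omega)}{\omega^2(\alpha_3+\alpha_3')}
 =1+\frac{\alpha_3\alpha_3'}{\alpha_3+\alpha_3'}.
\]
In particular $S(1)$ is bounded for the given weights. By~\eqref{eq:cont} and the
Cauchy--Schwarz inequality, the error term in~\eqref{eq:disc} is $o(1)$.

\emph{The sums over $\nu$.} The factors $E_p(0)$ are bounded away from zero, and
$E_p(1)=p^{-1/2}\bar y_p+k_p(1)+O(p^{-1})$. The first sum over $\nu$ multiplies
the Euler product by
\[
 \sum_p\sum_{i\ge1}\frac{\Lambda_L(p^i)}{p^{i/2}}\frac{E_p(i)}{E_p(0)}
 =\sum_p\frac{|\lambda(p)|^2\log p}p\bigl(p^{-\alpha_1'/\LL}-p^{-\alpha_2'/\LL}\bigr)+O(1).
\]
By (F2) this is $\LL(1/\alpha_1'-1/\alpha_2')+O(1)$. In the same way the second
sum gives $\LL(1/\alpha_1-1/\alpha_2)+O(1)$. By dominated convergence, $\E[H]$
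tends to the integral against the two densities of
\[
 \varrho\,\Bigl(2-\frac1{\alpha_1}-\frac1{\alpha_1'}+\frac1{\alpha_2}+\frac1{\alpha_2'}\Bigr)
 \Bigl(1+\mathbf 1_{j=2}\frac{\alpha_3\alpha_3'}{\alpha_3+\alpha_3'}\Bigr).
\]
Multiplying out, with the second form of $\varrho$, shows that the product of the
first two factors is
$\QQ(e^{-\alpha_1u-\alpha_2v},e^{-\alpha_1'u-\alpha_2'v})$. The last fraction is
$\int_0^\infty(e^{-\alpha_3x})'(e^{-\alpha_3'x})'\,dx$. The three limits follow
by bilinearity.
\end{proof}

\emph{A short mollifier.} Let $F=f(u)\phi(v/\beta)$ and $G=g(u)\phi(v/\beta)$, so
that $X_F=L_fM$. Suppose that $f$ and $g$ vanish for $u\ge1$, and that on
$[0,1]$ they have size and total variation $O(1)$ and derivatives $O(1/\beta)$.
Substituting $F^\circ=f'\phi(v/\beta)-\beta^{-1}f\phi'(v/\beta)$ in the
definition of $\QQ$ gives
\begin{equation}\label{eq:short}
 \QQ(F,G)=\frac J\beta\,Q(f,g)+O(1),\qquad J=\int_0^1\phi'^2\ge1 .
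\end{equation}
This applies to $a_0$ and to $(1-u)a_0$. In particular
\begin{equation}\label{eq:U}
 \E\bigl[U^2|M|^2\bigr]\ll1/\beta .
\end{equation}

\section{Regular zeros}\label{sec:upper}

Let
\[
 P(t)=\sum_{2\le n\le z}\frac{\Lambda_L(n)}{n^{1/2+it}\log n},\qquad
 t_y=t+\frac y{\log z},
\]
and put $\Delta_1(y)=P_z(t_y)-P(t)$ and $\Delta_2(y)=P(t_y)-P(t)$. We call
$t\in[T,2T]$ \emph{regular} if
\[
 \Theta(t):=\sum_{i=1}^2\int_{\mathbb R}
 \frac{|\Delta_i(y)|^2+|\Delta_i'(y)|^2}{(1+|y|)^{3/2}}\,dy\ \le\ R .
\]

\begin{lemma}[irregular zeros]\label{lem:irregular}
$\E\bigl[\mathbf 1_{\Theta>R}\,U^2|M|^2\bigr]\ll1/(R\beta)$.
\end{lemma}

\begin{proof}
Let $f=a_0$ or $f=(1-u)a_0$, and let $X=L_fM=\sum x_nn^{-s}$. It suffices to
prove that $\E[\Theta|X|^2]\ll1/\beta$. Write $n_z$ for the largest divisor of
$n$ composed of primes up to $z$. We first show that
\begin{equation}\label{eq:weighted}
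 \sum_n\frac{d(n_z)|x_n|^2}n\ll\frac1\beta .
\end{equation}
The function $v\mapsto f(u_n-\beta v)\phi(v)$ is supported in $[-1,1]$, and each
of its derivatives is bounded uniformly in $\beta$ and $n\le T$. Fourier
inversion and the Cauchy--Schwarz inequality give, for every $N$,
\[
 |x_n|^2\ll_N\int\frac{|g_y(n)|^2\,dy}{(1+|y|)^N},\qquad
 g_y(n)=\sum_{m\mid n_z}\lambda(n/m)\mu_L(m)m^{-iy/\log z}.
\]
The function $g_y$ is multiplicative and $|g_y(p^e)|\le4(e+1)$. We have
$g_y(p)=\lambda(p)$ for $p>z$, and $g_y(p)\ll\min(1,|y|\log p/\log z)$ for
$p\le z$. Bounding the sum by an Euler product and using~\eqref{eq:mertens} at
$0$, we get
\[
 \sum_{n\le T}\frac{d(n_z)|g_y(n)|^2}n\ll\frac{(2+|y|)^{O(1)}}\beta .
\]
This proves~\eqref{eq:weighted}.

Each of $\Delta_i(y)$ and $\Delta_i'(y)$ is a Dirichlet polynomial
$Z=\sum c_\nu\nu^{-s}$ over the prime powers $\nu\le z$, with
$c_\nu\ll\min(1,(1+|y|)\log\nu/\log z)$. Hence
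$\sum d(\nu)|c_\nu|^2/\nu\ll\log(2+|y|)$. An integer $n$ has at most $d(n_z)$
divisors $\nu$ of this kind. So by the Cauchy--Schwarz inequality
\[
 \|XZ\|^2\le\sum_\nu\frac{d(\nu)|c_\nu|^2}\nu\sum_n\frac{d(n_z)|x_n|^2}n
 \ll\frac{\log(2+|y|)}\beta .
\]
The length of $XZ$ is at most $T^{1-\beta}$. Apply Corollary~\ref{cor:upper},
whose error term is uniform in $y$, and integrate.
\end{proof}

Next we remove the small primes from $L$. By (F4),
\begin{equation}\label{eq:Ltilde}
 \widetilde L(t):=|L(\tfrac12+it)|\,e^{-\re P_z(t)}\ \le\ e^{C/\beta}
 \qquad(T/2\le t\le3T).
\end{equation}

\begin{lemma}[two shifts]\label{lem:shifts}
Let $\beta$ be small enough and $|y_1|,|y_2|\le\sqrt T$. Then
\[
 \E\bigl[\widetilde L(t_{y_1})\widetilde L(t_{y_2})\bigr]\ll\beta^{-11/10}.
\]
If $\beta^{1/2}\le|y_1-y_2|\le\LL^{1/2}$, the bound is $O(\beta^{-4/5})$.
\end{lemma}

\begin{proof}
We follow~\cite{Sou}. Put $\ell=\log(1/\beta)$ and
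\[
 v=\sum_{z<p\le T}\frac{|\lambda(p)|^2}p
 \bigl|p^{-iy_1/\log z}+p^{-iy_2/\log z}\bigr|^2 .
\]
By~\eqref{eq:mertens}, $v\le4\ell+O(1)$ always, and $v\le3\ell+O(1)$ in the
second case. Let $G$ be the logarithm of the product in the lemma. The zeros
with $G\le\ell/4$ contribute $O(\beta^{-1/4})$. By~\eqref{eq:Ltilde}, every other
zero has $2k<G\le2k+2$ for an integer $k$ with $\ell/8-1\le k\le C/\beta$.

For such a $k$ use (F4) with $x=T^{100C/k}$, which lies between $z$ and $T$.
This gives $G\le\re S+k/50$, where $S=\sum_{i=1}^2(P_x-P_z)(t_{y_i})$. Write
\[
 S=S_1+S_2+S_3+O(1).
\]
Here $S_1$ contains the primes $z<p\le T^{1/(2k)}$, $S_2$ the other primes, and
$S_3$ the squares of primes. Then $\|S_1\|^2\le v$ and $\|S_3\|\ll1$. Also
$\|S_2\|\ll1$: its coefficients at $p\le z$ are $O(\log p/\log z)$, and its other
primes lie in $(T^{1/(2k)},x]$. At the zeros in question, either
$|S_1|\ge1.96k$ or $\max(|S_2|,|S_3|)\ge k/200$.

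For $i=1,2,3$ we have $\|S_i^m\|^2\le m!\,\|S_i\|^{2m}$. Apply
Corollary~\ref{cor:upper} to $S_1^k$, and to $S_2^m$ and $S_3^m$ with
$m=\lfloor k/(200C)\rfloor$. All three have length at most $T^{1/2}$. As $k$ is
large, Markov's inequality gives
\[
 \E\,\mathbf 1_{2k<G\le2k+2}\ll\frac{k!\,v^k}{(1.96k)^{2k}}+e^{-3k}+o(1).
\]
Multiply by $e^{2k+2}$, use $k!^2\ll k(k/e)^{2k}$, and sum over $k$. The result
is
\[
 \ll1+\sum_k\frac k{k!}\Bigl(\frac v{3.84}\Bigr)^k\ll(1+v)\,e^{v/3.84}.
\]
Since $4/3.84<\frac{11}{10}$ and $3/3.84<\frac45$, both bounds follow.
\end{proof}

\begin{proposition}[regular zeros]\label{prop:regular}
At every regular $t$ we have $U|M|\ll_{R,\beta}1$. Moreover
\[
 \E\bigl[\mathbf 1_{\Theta\le R}\,E^2|M|^2\bigr]\ll_R\beta^{-4/5}.
\]
\end{proposition}

\begin{proof}
Let $t$ be regular. Sobolev's inequality on intervals of length one gives
$\Delta_i(y)\ll\sqrt R\,(1+|y|)^{3/4}$. The Dirichlet series of $e^{-P}$
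converges absolutely, and its coefficients for $n\le z$ are $\mu_L(n)$.
Therefore
\[
 M=\int\hat\phi(y)\,e^{-P(t_y)}\,dy\ll_Re^{-\re P(t)},
\]
because $\frac34<\frac56$. It follows that, for $|y|\le\sqrt T$,
\begin{equation}\label{eq:LM}
 |L(\tfrac12+it_y)|\,|M(\tfrac12+it)|
 \ll_R\widetilde L(t_y)\exp\bigl(O(\sqrt R\,(1+|y|)^{3/4})\bigr).
\end{equation}
Now use~\eqref{eq:fourier}, with $y/\beta$ in place of $y$. The range
$|y|>\sqrt T$ is negligible, since $L$ has polynomial growth. For $A_0$ and $D_0$
we may take Gevrey weights with compact support that depend only on $\beta$.
Then~\eqref{eq:LM} and~\eqref{eq:Ltilde} give the first claim.

The weights of $A_1$ and $D_1$, as functions of $(u-1)/\beta$, are supported in
$[-5,2]$, and they are Gevrey functions uniformly in $\beta$ and $t$. Hence
\[
 E|M|\ll_R1+\int_{|y|\le\sqrt T}\widetilde L(t_y)\,e^{-|y|^{4/5}}\,dy .
\]
Square this, average over all zeros, and apply Lemma~\ref{lem:shifts}. The pairs
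$(y_1,y_2)$ that do not fall under its second case have total weight
$O(\beta^{1/2})+o(1)$. So the mean is
$\ll_R\beta^{-4/5}+\beta^{1/2-11/10}\ll\beta^{-4/5}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:general}}\label{sec:proof}

\emph{The correction.} Let $b=\frac35$. The functional $\mathcal E(b,\cdot)$ is
continuous on $L^2(\Delta)$. By Lemma~\ref{lem:choice} we can therefore fix
$r\in C_c^\infty(\Delta)$ with
\[
 \mathcal E(b,r)\le2b-\tfrac1{2400}.
\]
Put $g(u,x)=\int_x^\infty r(u,x')\,dx'$ and
\[
 B(s)=\sum_{n,l}\frac{\lambda(n)\mu(l)}{(nl)^s}\,g(u_n,u_l).
\]
Then $BM=X_\Phi$ with $\Phi=g(u,x)\phi(v/\beta)$, cut off for negative $x$. Also
$g(u,0)=c(u)$ and $\partial_xg=-r$. If $\beta$ is small,
Proposition~\ref{prop:limit} applies to $A_0M$, $D_0M$ and $BM$ with
$\eta=\beta$. On $[0,\infty)$ the function $a_0$ differs from
$\mathbf 1_{[0,1]}$ only on an interval of length $5\beta$, and
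$Q\bigl(\mathbf 1_{[0,1]},(1-u)\mathbf 1_{[0,1]}\bigr)=\frac12$. So
\eqref{eq:short} gives
\begin{align}
 \frac\beta J\,\E\bigl[4b\re(A_0\bar D_0)\,|M|^2\bigr]&=2b+O(\beta),\label{eq:left}\\
 \frac\beta J\,\E\bigl[|bA_0+D_0-\zeta B|^2\,|M|^2\bigr]&=\mathcal E(b,r)+O(\beta).\label{eq:right}
\end{align}

\emph{The four kinds of zeros.} Let $\mathcal G$ be the set of simple zeros of $L$
with $T<\gamma<2T$ at which $\zeta$ does not vanish, and put
\[
 \Psi=\bigl(4b\re(A_0\bar D_0)-|bA_0+D_0-\zeta B|^2\bigr)|M|^2 .
\]
We bound $\Psi$ from above at each zero of $L$ in this range.
\begin{itemize}
\item If $\zeta(\rho)=0$, then $\Psi=-|bA_0-D_0|^2|M|^2\le0$.
\item If $\gamma$ is not regular, we use $\Psi\le U^2|M|^2$. By
Lemma~\ref{lem:irregular} these zeros contribute at most $O(1/(R\beta))$ to
$\E\Psi$.
\item If $\gamma$ is regular and $\rho$ is multiple, we use
Lemma~\ref{lem:multiple} and $|M|^2\ll T^{2\beta}$. By~\eqref{eq:U},
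Proposition~\ref{prop:regular} and the Cauchy--Schwarz inequality, these zeros
contribute at most $O_R(\beta^{-9/10})$.
\item All other zeros are regular and belong to $\mathcal G$. At each of them
$\Psi\le U^2|M|^2\ll_{R,\beta}1$, by Proposition~\ref{prop:regular}.
\end{itemize}

\emph{Conclusion.} Subtracting~\eqref{eq:right} from~\eqref{eq:left}, we obtain
\[
 \frac1{2400}+O(\beta)\ \le\ \frac\beta J\,\E\Psi\ \le\
 O\Bigl(\frac1R\Bigr)+O_R\bigl(\beta^{1/10}\bigr)
 +O_{R,\beta}\Bigl(\frac{|\mathcal G|}{T\log T}\Bigr).
\]
Choose first $R$ large and then $\beta$ small, so that the three error terms
without $\mathcal G$ have absolute values adding up to less than $\frac1{4800}$.
Then $|\mathcal G|\gg T\log T$ for all large $T$. \qed

\section{Limits of the argument}\label{sec:limits}

\emph{The margin.} Without the correction,
$\mathcal E(b,0)-2b=(b-\frac12)^2+\frac16$, so no value of $b$ works. For
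$b=\frac35$ and the constant function $r=\frac45$ one finds
\[
 \mathcal E(b,r)=\frac{16}{15}+\frac4{25}-\frac2{75}=2b .
\]
This choice gives each term the usual mollifier with a linear weight, and it
only reaches equality. The strict inequality in Lemma~\ref{lem:choice} comes from
the dependence of $r$ on $x$. The margin is an exact rational number, and no
step of the proof uses a computer.

\emph{What is not proved.} We have not computed the proportion. The proof loses a
factor $e^{O(1/\beta)}$ in~\eqref{eq:Ltilde}, so its value would be very small.
Cyclic cubic fields are not covered: for them $\zeta_K/\zeta$ is not cuspidal,
(F2) fails, and the form $Q$ is a different one.

\end{document}
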